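\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\newcommand\D{\mathcal D}
\newcommand\eps{\varepsilon}

\title{Automorphisms of free groups\\ that act trivially on free Burnside groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $F_r$ be the free group of rank $r\ge2$, and let $F_r^n$ be the subgroup generated by all $n$th powers. The \emph{free Burnside group} $B(r,n)=F_r/F_r^n$ is infinite when $n$ is large and odd, by the theorem of Novikov and Adian \cite{NA}. Since $F_r^n$ is characteristic, there are homomorphisms
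$$\Aut(F_r)\to\Aut(B(r,n)),\qquad \Out(F_r)\to\Out(B(r,n)).$$

Some elements of their kernels are easy to write down. Given any basis $a_1,\dots,a_r$ of $F_r$ and any $w\in\langle a_2,\dots,a_r\rangle$, the automorphism that sends $a_1$ to $a_1w$ and fixes $a_2,\dots,a_r$ will be called a \emph{twist}. Its $n$th power acts trivially on $B(r,n)$. Let $\D_n$ be the normal subgroup of $\Aut(F_r)$ generated by the $n$th powers of twists and of inner automorphisms. We show that nothing else acts trivially.

\begin{maintheorem}
For each $r\ge2$ there exists $n_0$ such that, for all odd $n\ge n_0$, the kernel of $\Aut(F_r)\to\Aut(B(r,n))$ equals $\D_n$. Consequently the kernel of $\Out(F_r)\to\Out(B(r,n))$ is generated by $n$th powers of twists.
\end{maintheorem}

Twists are Dehn twists in the sense of Cohen and Lustig \cite{CL}, and the $n$th power of any Dehn twist along a cyclic splitting is trivial in $\Out(B(r,n))$. So the theorem also says that the quotient of $\Out(F_r)$ by the $n$th powers of all Dehn twists embeds in $\Out(B(r,n))$.

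Earlier results on these homomorphisms concern particular elements and subgroups. Bridson and Vogtmann \cite{BV} used them to show that quotients of $\Aut(F_r)$ by powers of Nielsen automorphisms can be infinite. Cherepanov \cite{Ch} found automorphisms whose images have infinite order. Coulon \cite{Co} proved that a torsion free subgroup of $\Out(F_r)$ defining a hyperbolic extension of $F_r$ injects into $\Out(B(r,n))$ once $n$ is odd and large in terms of the subgroup. The closest work is that of Coulon and Hilion \cite{CH}, who proved that an outer automorphism grows exponentially if and only if its image has infinite order for some $n$. They also showed that the kernel can contain fully irreducible elements, which they built as products of powers of Dehn twists. To our knowledge no generating set for the kernel was known. In the Main Theorem the bound on the exponent depends only on the rank.

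For comparison, Coulon, Sisto and Wilton \cite{CSW} consider the quotient of a closed surface group by the $n$th powers of simple closed curves. For suitable $n$ they identify its outer automorphism group with the extended mapping class group modulo $n$th powers of Dehn twists. Their proof of injectivity rests on annular subsurface projections, and they name the lack of such projections as an obstacle for free groups \cite[Section~1.3]{CSW}. Our proof uses Stallings folds instead. It does not treat even exponents, or the quotient of $F_r$ by powers of primitive elements alone, and it gives no explicit value of $n_0$.

\subsection*{Outline of the proof}

We show that any basis of $F_r$ can be changed by an element of $\D_n$ so that none of its words travels almost all the way around a Burnside relator. The main difficulty is that such a passage need not be visible as a power in the word, because it may be periodic only modulo shorter relators. Our one substantial outside tool is Ol'shanskii's theory of $B(r,n)$ \cite{Ol}.

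\subparagraph{Section~\ref{SecLimits}.} We let $n$ tend to infinity, as in \cite{CS,CSW}, and show that all rescaled limits of the Cayley graphs are trees of circles. Similar limits occur for graded small cancellation groups in \cite{OOS}.

\subparagraph{Section~\ref{SecShifts}.} Ol'shanskii's presentation singles out a generator, up to inversion, of each maximal cyclic subgroup. We show that these generators do not depend on the choice of basis of the free group.

\subparagraph{Section~\ref{SecConvex}.} We prove that if a free factor with short generators follows a definite fraction of a relator, then it contains the period of that relator modulo shorter relators. The method of minimizing the volume of a labelled graph goes back to Arzhantseva and Ol'shanskii \cite{AO}.

\subparagraph{Sections~\ref{SecUnwound} and~\ref{SecMain}.} We define a complexity for bases. If a basis travels almost around a relator, we stop its fold sequence at a well chosen moment, and Section~\ref{SecConvex} supplies a twist whose $n$th power lowers the complexity.

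\section{Limits of Burnside groups}\label{SecLimits}

\subsection{Periods and axes}

Let $N\ge2$ and let $n$ be large and odd. In \cite[Chapter~6]{Ol} the group $B(N,n)=G(\infty)$ is obtained as the direct limit of groups $F_N=G(0)\to G(1)\to\cdots$; see \cite[Section~3.1]{OO} for a summary. One passes from $G(j-1)$ to $G(j)$ by imposing $A^n=1$ for certain cyclically reduced words $A$ of length $j$, the \emph{periods of rank $j$}. These are not proper powers, and the periods of rank $1$ are the letters. A \emph{periodic word of rank $j$} is a subword of a positive or negative power of such a period.

Let $X(i)$ be the Cayley graph of $G(i)$. An \emph{axis} of rank $j\le i+1$ is the image $c\subset X(i)$ of a path labelled $\cdots AAA\cdots$, where $A$ is a period of rank $j$. We write $|c|=nj$. The axis is a \emph{cell} if $j\le i$, and a \emph{line} if $j=i+1$. The two group elements that translate $c$ along itself by one period are its \emph{shifts}. Thus an element of $B(N,n)$ is a shift if and only if it is conjugate to a period or to the inverse of one.

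\begin{proposition}[Ol'shanskii]\label{PropOl}
There is $\theta_0>0$ such that, for each $\theta>0$, the following hold for all sufficiently large odd $n$, all $N\ge2$, and all $i\le\infty$.
\begin{description}
\item[(O1)] Let $q_1q_2q_3$ be a closed path in $X(i)$ with nonempty, cyclically reduced label. Then there are a cell $c$ and successive nonoverlapping arcs $v_1,v_2,v_3$ of $c$, some possibly absent, of total length $>(1-\theta)|c|$, with the following property. Each $v_k$ has its initial and terminal points within $\theta|c|$ of those of a subpath $u_k\subset q_k$, and $|u_k|\ge|v_k|-\theta|c|$.
\item[(O2)] Cells are embedded circles and lines are embedded copies of $\mathbf R$. Distance along an axis is at most $1+\theta$ times distance in $X(i)$.
\item[(O3)] Suppose two points of an axis $c$ are at distance $d$, and both lie within $\theta_0d$ of an axis $c'$. If $c$ and $c'$ have rank $\le\theta_0d$, then $c=c'$.
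\item[(O4)] A word of length $<n(i+1)/2$ that is trivial in $B(N,n)$ is trivial in $G(i)$.
\item[(O5)] In $B(N,n)$, each nontrivial element has cyclic centralizer of order $n$, and is conjugate to $A^k$ for a period $A$ and $0<|k|<n/2$. Every conjugate of such an $A^k$ has length $\ge|k||A|/2$. Conjugate elements $g,h$ have a conjugator of length $\le|g|+|h|$.
\end{description}
\end{proposition}

\begin{proof}
All references are to \cite{Ol}. Reduced diagrams over $G(i)$ are A-maps (Lemma~19.4), and the auxiliary parameters can be taken as small as we wish when $n$ is large (\S15.1). Statement (O1) is Corollary~16.1 with Lemmas~15.3 and~15.4, and (O4) follows from Corollary~17.1.

If a boundary section of a diagram runs along an axis, one can cut away the cells compatible with it. This replaces the section by a path on the same axis with the same endpoints, which is smooth (Lemma~19.5). Theorem~17.1 then gives (O2), and its annular case gives the lower bound in (O5). The rest of (O5) is contained in Lemmas~18.1, 18.2, 18.5 and Theorem~19.5.

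For (O3), take a diagram with smooth sections on $c$ and $c'$ and two other sides of length $\le\theta_0d$. For small $\theta_0$, Lemmas~17.3 and~17.5 give a long narrow subdiagram whose rank is less than the ranks of $c$ and $c'$. By Lemmas~18.6--18.9 the two periods agree and the two sections are compatible, which means that $c=c'$.
\end{proof}

By (O2), the stabilizer of an axis is generated by either of its shifts.

\begin{lemma}\label{LemDisplace}
Every $h\ne1$ in $B(N,n)$ stabilizes a cell. Let $c$ be such a cell, $u$ a shift of $c$, and $x$ a vertex with $d(x,hx)=R$. Then $c$ has rank $\le2R$, and $d(x,c)\le3R$, and $d(x,ux)\le8R$.
\end{lemma}

\begin{proof}
We use (O5) throughout. Write $u=gA^{\pm1}g^{-1}$ and $h=gA^kg^{-1}$, with $g\in c$ and $0<|k|<n/2$. Then $|k||A|\le2R$, and $x^{-1}hx=zA^kz^{-1}$ with $|z|\le3R$. The element $g^{-1}xz$ centralizes $A^k$, so it lies in $\langle A\rangle$. Hence $xz\in c$ and $x^{-1}ux=zA^{\pm1}z^{-1}$.
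\end{proof}

\subsection{Trees of circles}

\paragraph{Conventions.} Fix a sequence of odd exponents $n\to\infty$ and a nonprincipal ultrafilter $\omega$. From now on every object, including $N$ and $i$, may depend on $n$. The exceptions are $r$ and anything called a constant. Assertions are meant for $\omega$-almost all $n$. We write $a\ll b$ or $a=o(b)$ if $\lim_\omega a/b=0$, and $a\lesssim b$ if $a$ is at most a constant times $b$. We write $a\asymp b$ if $a\lesssim b\lesssim a$. An estimate that holds for every sequence of objects of some kind holds uniformly for those objects, since one can choose the worst object for each $n$.

For $s\gtrsim1$, the \emph{limit at scale $s$} is the ultralimit $X_\omega$ of the spaces $X(i)$ with distances divided by $s$, based at the points under discussion. Limits of subsets and maps also carry the subscript $\omega$. By (O2), the limit of a cell with $|c|\asymp s$ is an isometrically embedded circle. The word \emph{circle} is reserved for these limits. Two sets \emph{share an arc} if their intersection contains a nondegenerate arc.

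\begin{proposition}\label{PropCactus}
In the limit at any scale $s$:
\begin{enumerate}
\item distinct axes of rank $\ll s$ have limits that meet in at most one point;
\item every simple closed curve is a circle.
\end{enumerate}
\end{proposition}

The proof is given in Section~\ref{SecCactusProof}. The proposition says that $X_\omega$ is tree-graded with respect to its circles, so the following standard facts hold; see \cite[Section~2]{DS}.
\begin{description}
\item[(T1)] Let $\sigma$ be an arc from $x$ to $y$. If it meets a circle in more than one point, then it meets it in a subarc $[a,b]$, and every path from $x$ to $y$ contains one of the two arcs of the circle bounded by $a,b$. A point of $\sigma$ interior to no such subarc lies on every path from $x$ to $y$. We call it a \emph{cut point} of $\sigma$.
\item[(T2)] A locally injective path is an arc, unless it goes all the way around a circle.
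\item[(T3)] An arc from $x$ to $y$ that covers at most the fraction $1-\kappa$ of each circle has length $\le d(x,y)/\kappa$. It is a geodesic if it covers at most half of each circle.
\item[(T4)] The limit of an axis of rank $\ll s$ contains every arc joining two of its points.
\end{description}

\begin{lemma}\label{LemBridge}
In $X_\omega$, let $\sigma$ be an arc from $x'$ to $y'$ through $m$, and let $p$ be a path from $x$ to $y$. Suppose that the geodesics $[x',x]$ and $[y,y']$, called the \emph{connectors}, are disjoint. Suppose also that the first misses the part of $\sigma$ from $m$ to $y'$, and the second misses the part from $x'$ to $m$. Then either $m\in p$, or $m$ lies on a circle that shares an arc with $p$.
\end{lemma}

\begin{proof}
If $m\notin p$, then by (T1) $m$ is interior to a subarc $[a,b]$ of $\sigma$ on a circle, and the complementary arc lies in $[x',x]\cup p\cup[y,y']$. The first connector misses $b$ and the second misses $a$. As they are disjoint, they cannot cover the complementary arc.
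\end{proof}

\subsection{Proof of Proposition~\ref{PropCactus}}\label{SecCactusProof}

Item (1) follows from (O3). If $s\lesssim1$ then $X_\omega$ is a tree by (O4), so we assume $s\gg1$.

First let $\lambda$ be a closed path of length $\asymp s$ that is a $K$-bi-Lipschitz embedding of a circle, for a constant $K$. We show that $\lambda_\omega$ is a circle. Divide $\lambda$ at three points with distinct limits, and apply (O1) with $\theta\to0$. Retain only those $v_k$ with $|v_k|\asymp|c|$. The corresponding $u_k$ have length $\gtrsim|c|$ by (O1), and length $\lesssim|c|$ because $\lambda$ is bi-Lipschitz. Each ends within $o(|c|)$ of the beginning of the next, so the gaps between them in $\lambda$ have length $o(|c|)$. Hence $|c|\asymp s$. The three division points lie in the gaps, so their limits lie on $c_\omega$. Fixing two of the points and varying the third, we see from (1) that $\lambda_\omega=c_\omega$.

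Now let $\ell\subset X_\omega$ be any simple closed curve and let $\kappa>0$. Choose $0<\delta<\kappa$ so that points of $\ell$ at distance $\le8\delta$ bound a \emph{short arc}, meaning one of diameter $<\kappa$ that occupies less than a tenth of the parameter circle. Take a fine subdivision $x_1,\dots,x_k$ of $\ell$ with consecutive distances $<\delta$, and let $P\subset X(i)$ be a geodesic polygon approximating it. Let $U$ be the subgraph spanned by the vertices within $3\delta s$ of a corner of $P$. Send each vertex of $U$ to the $x_j$ of a nearest corner, and each edge to a short arc. This assigns a degree to every closed path in $U$, and $P$ has degree $1$.

Give weight $1$ to the edges of $P$ and weight $k$ to all other edges. Let $\lambda$ be a closed path in $U$ of nonzero degree and least weight. Its weight is at most $k\delta s$, so its length outside $P$ is at most $\delta s$. Closed paths that short have degree $0$, so $\lambda$ meets $P$ and stays within $\delta s$ of it. If two vertices of $\lambda$ are at distance $d<\delta s$, a geodesic between them lies in $U$, and can replace one of the two arcs of $\lambda$ while keeping the degree nonzero. That arc therefore has length $\le kd$. For $d\ge\delta s$ both arcs have length $\le kd$. So $\lambda$ is $k$-bi-Lipschitz, and $\lambda_\omega$ is a circle at Hausdorff distance $\le4\kappa$ from $\ell$. By (O3) this circle is the same for all small $\kappa$, and so it equals $\ell$. \qed

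\section{Shifts and free factors}\label{SecShifts}

A free factor $H<F_N$ is a retract, so its image $\bar H<B(N,n)$ is the free Burnside group $H/H^n$. A nontrivial element of $\bar H$ has a centralizer of order $n$ both in $\bar H$ and in $B(N,n)$. Therefore:
\begin{equation}\label{EqRoot}
\text{if $1\ne h\in\bar H$ stabilizes a cell, then the shifts of that cell lie in $\bar H$.}
\end{equation}
The aim of this section is Lemma~\ref{LemRoot}, a metric version of \eqref{EqRoot}.

\begin{lemma}\label{LemShift}
If $u$ and $u^k$ are both shifts in $B(N,n)$, then $k\equiv\pm1\pmod n$. Under the maps induced by $\Aut(F_N)$ and by the standard inclusions $F_N<F_{N'}$, an element is a shift if and only if its image is. In particular, primitive elements of $F_N$ map to shifts.
\end{lemma}

\begin{proof}
Let $\alpha$ be induced by the identity, an elementary Nielsen automorphism, or a standard inclusion. It changes the lengths of conjugacy classes by a factor of at most $2$. Suppose $A,A'$ are periods and $\alpha(A)$ is conjugate to $A'^k$, with $|k|<n/2$. Since $\alpha(A)$ has order $n$, there is $k'$ with $kk'\equiv1\pmod n$ and $|k'|<n/2$, and $\alpha(A^{k'})$ is conjugate to $A'$. By (O5),
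$$|k||A'|\le4|A|\quad\text{and}\quad|k'||A|\le4|A'|.$$
Thus $|kk'|\le16$, so $kk'=1$ and $k=\pm1$. All the assertions follow, since every element is a power of a shift.
\end{proof}

\begin{lemma}\label{LemStandard}
Let $Z\subset X(\infty)$ be the Cayley graph of the subgroup $\bar H$ generated by some of the letters, and let $K$ be a constant. A $K$-bi-Lipschitz edge path with endpoints in $Z$ lies in $Z$.
\end{lemma}

\begin{proof}
Deleting the other letters gives a $1$-Lipschitz retraction $\rho$ onto $Z$. Suppose that a point $m$ of the path is at maximal distance $s>0$ from $Z$, and work at scale $s$. Follow the path from $m$ in each direction for length $3Ks$, or until it ends, and connect the two ends to nearest points of $Z$. By Lemma~\ref{LemBridge}, $m$ lies on a circle $c_\omega$ that shares an arc with $Z_\omega$.

So there are a shift $u$ of $c$, a vertex $z\in Z$ over the circle, and $l\asymp n$ with $l<n/2$, such that $uz$ and $u^lz$ are within $o(s)$ of $Z$. These points are then within $o(s)$ of $\rho(u)z$ and $\rho(u)^lz$ respectively. Hence $z$ and $\rho(u)^lz$ have distinct limits on $c_\omega$, and $\rho(u)$ moves each of them by $o(s)$. By Lemma~\ref{LemDisplace} and Proposition~\ref{PropCactus}(1), the nontrivial element $\rho(u)$ stabilizes $c$. By \eqref{EqRoot} we have $u\in\bar H$, so $c_\omega\subset Z_\omega$. This contradicts the choice of $m$.
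\end{proof}

\begin{lemma}\label{LemRoot}
Let $\Theta$ be a finite connected graph with edges of length $1$, whose fundamental group is identified with a free factor $H<F_r$. Let $Y$ be its cover with deck group $\bar H$. If $u\in B(r,n)$ is a shift and $1\ne u^k\in\bar H$, then $u\in\bar H$, and for each vertex $y\in Y$,
$$d_Y(y,uy)\le8\,d_Y(y,u^ky).$$
\end{lemma}

\begin{proof}
Let $F_N$ be free on the edges of $\Theta$, with an extra letter if $\Theta$ has only one edge. Identifying all vertices of $\Theta$ exhibits $H$ as a free factor of $F_N$, and gives an equivariant map from $Y$ to the Cayley graph of $B(N,n)$. By \eqref{EqRoot} we have $u\in\bar H$, and by Lemma~\ref{LemShift} it is a shift of $B(N,n)$. In view of Lemma~\ref{LemDisplace}, it suffices to show that $Y$ is isometrically embedded.

Let $p$ be a path in $\Theta$ from $v$ to $v'$, and let $w$ be a geodesic word equal to $p$ in $B(N,n)$. We must show that $w$ also spells a path from $v$ to $v'$. Adjoin a letter $s_a$ for each vertex $a$. Let $\alpha$ be the automorphism that fixes these letters and sends an edge $e$ from $a$ to $b$ to $s_a^{-1}es_b$. (The extra letter, if present, does not occur in $w$.) Then $s_v\alpha(p)s_{v'}^{-1}=p$. So the reduced form $w'$ of $s_v\alpha(w)s_{v'}^{-1}$ equals $w$ in the enlarged Burnside group.

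The word $w'$ is obtained from $w$ by inserting a pair $s_as_b^{-1}$ at each place where $w$ fails to be a path from $v$ to $v'$. It is uniformly bi-Lipschitz: long subwords are controlled because $w$ is geodesic and $\alpha^{-1}$ is $3$-Lipschitz, and short subwords are geodesic by (O4). By Lemma~\ref{LemStandard} it contains no letter $s_a$.
\end{proof}

\section{Convex graphs for free factors}\label{SecConvex}

For the rest of the paper $F=F_r$, $G=B(r,n)$, and $X=X(\infty)$. We fix a finite $i$, depending on $n$, and set
$$L=n(i+1).$$
For $g\in F$, let $\|g\|$ be the length of its image in $G(i)$. If $\|g\|\ll L$ then by (O4) this is also the length of its image in $G$.

\subsection{Labelled graphs and convexity}

A \emph{labelled graph} is a finite, connected, based graph $\Theta$ with edges labelled by elements of $F$, such that reading labels maps $\pi_1\Theta$ isomorphically onto a free factor $H=H(\Theta)$ of $F$. An edge labelled $g$ has length $\|g\|$, and $E=\vol\Theta$ is the total length.

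Suppose that $E\ll L$ and that all edges have positive length. Let $Y$ be the cover of $\Theta$ with deck group $\bar H$. Subdividing each edge so that it spells a geodesic word for its label in $G(i)$, we get an equivariant map $f\colon Y\to X$. Vertices of $Y$ include the subdivision points.

\begin{definition}
Such a labelled graph is \emph{convex} if the following hold.
\begin{description}
\item[(C1)] There is a constant $C$ with $d_Y(x,y)\le C\,(d(fx,fy)+E)$ for all vertices $x,y\in Y$.
\item[(C2)] Let $c$ be a cell with $|c|\gg E$, and let $\gamma\subset Y$ be a geodesic of length $\lesssim|c|$. If $f(\gamma)_\omega$ shares an arc with $c_\omega$ at scale $|c|$, then the shifts of $c$ lie in $\bar H$.
\item[(C3)] If $\sigma\subset X$ is a geodesic with $|\sigma|\gg E$, then there are only $o(n)$ cosets $g\bar H$ for which $gf(Y)$ passes within $|\sigma|/100$ of both ends of $\sigma$.
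\end{description}
\end{definition}

\begin{proposition}\label{PropConvex}
For each labelled graph $\Theta_0$ with $\vol\Theta_0\ll L$, there are a convex graph $\Theta$ and $g_0\in F$ such that $H(\Theta_0)=g_0H(\Theta)g_0^{-1}$ and $\|g_0\|+\vol\Theta\lesssim\vol\Theta_0$.
\end{proposition}

We first deduce the one consequence that is used later.

\begin{corollary}\label{CorLoop}
Let $\Theta_0$ be a labelled graph with $\vol\Theta_0\ll L$. Suppose that a line $c\subset X(i)$ passes within $o(L)$ of $1$ and of some $g\in H(\Theta_0)$, where $0<\lim_\omega\|g\|/L<1$. Then each shift of $c$ is the image in $G(i)$ of an element of $H(\Theta_0)$.
\end{corollary}

\begin{proof}
After conjugating by $g_0$ we may assume that $\Theta_0$ is convex. Let $y\in Y$ be the base point. The line projects to a cell of length $L$ in $X$, and at scale $L$ the points $1,g$ have distinct limits on this circle. By (C1) the geodesic from $y$ to $gy$ has length $\lesssim L$, and by (T1) its image shares an arc with the circle. Let $u$ be a shift of $c$; it has length $\ll L$. By (C2) its image in $G$ lies in $\bar H$, and by (C1) that image is represented by some $\lambda\in H$ with $\|\lambda\|\ll L$. By (O4), $\lambda=u$ in $G(i)$.
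\end{proof}

The rest of this section proves Proposition~\ref{PropConvex}, by induction on the rank of $H(\Theta_0)$. In rank $0$ we take $\Theta$ to be a point.

\subsection{Graphs of least volume}

Choose $(\Theta,g_0)$ with $H(\Theta_0)=g_0H(\Theta)g_0^{-1}$ so as to minimize $\|g_0\|+\vol\Theta$. We may assume that $\Theta$ has no vertex of valence $1$, and none of valence $2$ except perhaps the base vertex. It then has at most $3r$ edges. Its volume $E$ is at least $1$, since primitive elements are nontrivial in $G$.

Call an edge \emph{long} if its length is $\asymp E$. Each component of the complement of the open long edges has volume $\ll E$, and has smaller rank than $\Theta$. Replace it by the convex graph provided by induction, and reattach the long edges at the base vertex of that graph. This changes their labels, and $g_0$, by elements of length $\ll E$. Call the result $\Theta$ again and its volume $E$. Then:
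\begin{itemize}
\item[$(*)$] no labelled graph with the same subgroup has volume less than $E$ by an amount $\asymp E$.
\end{itemize}
We shall prove that $\Theta$ is convex.

The components in $Y$ of the preimages of the inserted convex graphs are called \emph{vertex spaces}. Each is a copy of the cover associated to its own convex graph, and so satisfies (C1)--(C3) with volume $\ll E$. A geodesic in $Y$ of length $\lesssim E$ is made of boundedly many \emph{pieces}, each lying in a long edge or in a vertex space.

\begin{lemma}\label{LemLocal}
There is a constant $C_1\ge1$ with the following property. Let $\gamma\subset Y$ be a geodesic from $x$ to $y$ of length $\lesssim E$. At scale $E$, the path $f(\gamma)_\omega$ is an arc or a point, and $|\gamma|\le C_1d(fx,fy)+o(E)$. Each circle either meets this arc in length $\le1$, or lies in $f(V)_\omega$ for a vertex space $V$ met by $\gamma$.
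\end{lemma}

\begin{proof}
Each piece has bi-Lipschitz image in the limit. The modifications of $\Theta$ below create labels of length $\lesssim E$, so their lengths can be measured in $X$.

\emph{(a) If a long edge $e$ ends in a vertex space $V$, then $f(e)_\omega$ meets $f(V)_\omega$ only at that end.} Otherwise, by (C1) for $V$, we could slide that end along a loop of length $\lesssim E$ in the inserted graph so as to shorten $e$ by an amount $\asymp E$. This contradicts $(*)$.

\emph{(b) The limit path is locally injective.} By (a), we need only consider long edges $e,e'$ of $\gamma$ separated by a piece of length $\ll E$ in a vertex space $V$. Suppose that their images meet at a small distance $t>0$ from the junction.

If the two ends at the junction project to different ends of edges of $\Theta$, slide one of them across the short piece and fold the two segments of length $tE$ together. This saves volume $tE-o(E)$, contradicting $(*)$.

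Otherwise some $h\ne1$ stabilizing $V$ takes $e$ to the reverse of $e'$. In the limit, $h$ fixes the junction and the meeting point. By Lemma~\ref{LemDisplace} both points lie on the limit of a cell of rank $\ll E$ stabilized by $h$. By \eqref{EqRoot} the shifts of this cell stabilize $V$. So the meeting point lies in $f(V)_\omega$, contradicting (a).

\emph{(c) Subpaths on a circle $S$.} If a piece in a vertex space $V$ shares an arc with $S$, then $S\subset f(V)_\omega$ by (C2). By (a), the subpath on $S$ does not extend beyond that piece, and by (C1) it omits a definite fraction of $S$.

Now let $\delta$ be a subpath on $S$, shorter than $S$, whose nondegenerate pieces all lie in long edges. We claim that it does not cross any interval of a long edge of $\Theta$ twice. If it did, take two consecutive crossings of a generic point of that interval. They differ by some $h\in\bar H$ that takes an arc of $S$ into $S$. By Proposition~\ref{PropCactus}(1), $h$ stabilizes the cell, and it rotates $S$ through a nonzero angle. The two crossings thus have the same direction, and $h$ is represented by a loop crossing the chosen point once. Such a loop is primitive. By Lemma~\ref{LemShift}, $h$ is a shift of the cell, so it fixes $S$ pointwise, a contradiction.

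It follows that $\delta$ has length $\le1$, and that it crosses some segment of $\Theta$ of length $\ge|\delta|/(3r+1)$ exactly once. Delete that segment, and add an edge joining the ends of $\delta$ and carrying the label of $\delta$. This preserves the subgroup. If $|\delta|=(1-\frac1{5r})|S|$, the new edge has length $|S|/5r$, which is less than that of the deleted segment, contradicting $(*)$. So every subpath on a circle omits a definite fraction of it. The lemma follows from (T2) and (T3).
\end{proof}

\subsection{Proof of Proposition~\ref{PropConvex}}

Fix a constant $C\ge5C_1+1$. Let $\Lambda$ be the least value of $d_Y(x,y)$ for which the inequality in (C1) fails, or $\infty$ if it never fails. Lemma~\ref{LemLocal} gives $\Lambda\gg E$.

For a vertex $o\in Y$, let $Z=Z_o$ be the image under $f$ of the ball of radius $\Lambda/3$ about $o$. A \emph{bump} consists of a vertex $o$, a geodesic edge path $[x',y']\subset X$, and a vertex $m$ on it, such that $d(m,fo)\le\Lambda/10C$ and
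$$d(m,Z)>2E,\qquad d(x',Z)\le\tfrac1{10}d(x',m),\qquad d(y',Z)\le\tfrac1{10}d(y',m).$$
Let $b$ be the minimum of $\Lambda$ and the lengths of all bumps.

We also use $\widehat Y=G\times_{\bar H}Y$. This is a disjoint union of copies of $Y$ at infinite mutual distance, one for each coset of $\bar H$, and $f$ extends to it equivariantly.

\paragraph{Step 1: Counting.} \emph{Let $\sigma\subset X$ be a geodesic with $E\ll|\sigma|\ll b$. Consider a family of geodesics in $\widehat Y$ of length $\le\Lambda/3$, whose ends map within $|\sigma|/100$ of the ends of $\sigma$. If their initial points are pairwise at least $10C|\sigma|$ apart, then the family has $o(n)$ members.}

Suppose it has $\gtrsim n$ members. No translate of $\sigma$ is a bump. So, for each member, the middle half of $\sigma$ has all its vertices within $2E$ of the image of the $\Lambda/3$-ball about the initial point.

Work at scale $E$, based at the midpoint of $\sigma$, so that $\sigma_\omega$ is bi-infinite. If $\sigma_\omega$ shares an arc with some circle, fix such a circle $S$ and write $\sigma_\omega\cap S=[z_-,z_+]$. If not, let $[z_-,z_+]$ be any segment of $\sigma_\omega$. Choose cut points of $\sigma_\omega$ strictly before $z_-$ and strictly after $z_+$, and choose points $x',y'$ at distance $3$ beyond these. Each member gives a geodesic $\gamma_k\subset\widehat Y$ of length $\lesssim E$ whose ends map within $2E$ of $x',y'$. These geodesics are pairwise at distance $\gg E$. By Lemma~\ref{LemLocal} and (T1), each $f(\gamma_k)_\omega$ is an arc through both cut points. After discarding at most half of the family, all contain the same arc $J$ from $z_-$ to $z_+$.

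The number of pieces of $\gamma_k$ is uniformly bounded. Passing to a subfamily, still of size $\gtrsim n$, we find a short subarc $J'\subset J$ that is covered by a single piece of each $\gamma_k$. We can arrange that these pieces all lie over one inserted graph, or all lie over one oriented long edge. In the first case they lie in distinct vertex spaces, by (C1) for that graph, and this contradicts (C3) for that graph.

So the pieces lie in distinct translates $h_ke$ of a long edge $e$, where $h_0=1$. Passing to a further subfamily of size $\gtrsim n$, we may assume that the positions of $J'$ along these edges differ by at most $|J'|/4$. Two of the positions differ by $o(E)$, so some $h_kh_l^{-1}\ne1$ fixes $J'$ pointwise. By Lemma~\ref{LemDisplace} and (T4), $J'$ lies on the limit of a cell $c$ of rank $\ll E$. Each $h_k$ takes a subarc of $J'$ into $J'$. It therefore stabilizes $c$, and rotates it by a distance $\lesssim E$. There are $\gtrsim n$ such rotations, so $|c|\lesssim E$. Hence $c_\omega$ is a circle, which must be $S$.

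The geodesics $h_k^{-1}\gamma_k$ pass through a common point of $e$ in the same direction. Their images then run along $S$ and leave it at the points $h_k^{-1}z_+$. For any constant $M$ we can choose $M$ indices for which these points are distinct. By Lemma~\ref{LemLocal}, $f_\omega$ is injective on the limit of $\widehat Y$ based at $e$. So $M-1$ of these geodesics branch off the remaining one at distinct points over $S$. Branching cannot occur inside a long edge. For large $M$, it follows that some piece in a vertex space $V$ has image sharing an arc with $S$. By (C2) all the $h_k$ stabilize $V$, and by (C1) they move that piece a distance $\lesssim E$. Thus the edges $h_ke$ are at mutual distance $\lesssim E$, a contradiction.

\paragraph{Step 2: Lifting circles.} \emph{Property \textup{(C2)} holds for cells with $E\ll|c|\lesssim b$. Moreover $\gamma_\omega$ meets a closed curve in $Y_\omega$ that maps homeomorphically onto $c_\omega$, and the inverse of this homeomorphism has constant speed.}

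We may shorten $\gamma$ so that $|\gamma|\le\Lambda/3$. There is an arc of $c$ of length $\asymp|c|$ that lies within $R\ll|c|$ of $f(\gamma)$. Choose a geodesic $\sigma$ with ends near the beginning of this arc, such that
$$R+E+|c|/n\ll|\sigma|\ll|c|.$$
Choose a shift $u$ of $c$ so that $u^l\sigma$ has its ends on the arc for $0\le l\le l_0$, where $l_0\asymp n$. Let $\gamma_l\subset\gamma$ be a subpath whose ends map within $R$ of those of $u^l\sigma$, and let $y_l$ be its initial point.

Apply Step~1 to the geodesics $u^{-l}\gamma_l$. We obtain $l$ and $0<k\ll n$ such that $u^{-l}y_l$ and $u^{-l-k}y_{l+k}$ are within $10C|\sigma|$ of each other. Thus $u^k\in\bar H$ and $d_Y(u^ky_l,y_{l+k})\ll|c|$. Also $d_Y(y_l,y_{l+k})\ll|c|$, since $|\gamma|<\Lambda$. Put $y=y_l$. Lemma~\ref{LemRoot} gives $u\in\bar H$ and $d_Y(y,uy)\ll|c|\lesssim\Lambda$. By induction on $t$, using the definition of $\Lambda$,
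$$d_Y(y,u^ty)\le C\,(t|c|/n+2R+E)$$
for as long as the right side is at most $\Lambda/2$. The orbit $\langle u\rangle y$ therefore converges to a Lipschitz closed curve. It has constant speed because $u$ is an isometry.

\paragraph{Step 3: Excluding bumps.} \emph{There is no bump of length $\ll\Lambda$. In particular $\Lambda\lesssim b$, and if $\Lambda=\infty$ there are no bumps.}

Otherwise take a shortest bump. Its length $b$ satisfies $E\lesssim b\ll\Lambda$. Let $fx,fy$ be points of $Z$ nearest to $x',y'$, with $x,y$ in the ball about $o$. Let $\gamma$ be a geodesic from $x$ to $y$. Then $d_Y(o,x)\le\Lambda/10+o(\Lambda)$ and $|\gamma|\lesssim b$. So everything at distance $\lesssim b$ from $\gamma$ maps into $Z$.

Suppose $b\gg E$, and work at scale $b$. We may assume $d(x',m)\ge b/2$. Let $m'$ be a vertex in the middle of $[x',m]$. As $[m',y']$ is not a bump, we have $m'\notin Z_\omega$. By Lemma~\ref{LemBridge}, $m'$ lies on a circle that shares an arc with $f(\gamma)_\omega$. By Step~2 this circle lies in $Z_\omega$, a contradiction.

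Suppose $b\asymp E$, and work at scale $E$, so that $d(m,Z_\omega)\ge2$. By Lemma~\ref{LemBridge}, $m$ lies on a circle $S$ that shares an arc with $f(\gamma)_\omega$. This arc has length $\le1$ by Lemma~\ref{LemLocal}, since $S\not\subset Z_\omega$. Let the bump run along $S$ for length $t_1$ before $m$ and $t_2$ after $m$. The complementary arc of $S$ is covered by $f(\gamma)_\omega$ and the two connectors. The first connector must travel $d(x',m)-t_1$ to reach $S$, so it covers at most $t_1/10$ of $S$. Likewise the second covers at most $t_2/10$. Since the bump is a geodesic,
$$t_1+t_2\le|S|-(t_1+t_2)\le1+(t_1+t_2)/10.$$
Hence $|S|\le20/9$ and $d(m,Z_\omega)\le10/9$, a contradiction.

\paragraph{Step 4: Conclusion.} Take $C=5C_1+1$ and suppose that $\Lambda<\infty$. At scale $\Lambda$ the map $f_\omega$ is locally $C$-bi-Lipschitz, so lifts of paths are determined by one point. Let $\gamma\subset Y$ be a geodesic of length $\lesssim\Lambda$. By Steps~2 and~3, a subpath of $\gamma_\omega$ that maps into a circle lies on a closed lift of constant speed. Being geodesic, it covers at most half of the circle. By (T2) and (T3), $f(\gamma)_\omega$ is a geodesic. Thus $f_\omega$ is globally $C$-bi-Lipschitz.

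It follows that the number $\Lambda'$, defined like $\Lambda$ but with constant $2C$, satisfies $\Lambda'\gg\Lambda$. Let $x,y$ be vertices at distance $\Lambda$ for which (C1) fails with constant $C$. By Step~3 for the constant $2C$, every vertex of a geodesic from $fx$ to $fy$ is within $2E$ of the image of the $\Lambda'/3$-ball about $x$. So $x$ is joined to $y$ in this ball by a chain of at most $d(fx,fy)/E+1$ steps, in which consecutive points have images at distance $\le5E$. Each step has length $\le12CE$, and therefore length $\le(5C_1+1)E$ by Lemma~\ref{LemLocal}. This gives $d_Y(x,y)\le C(d(fx,fy)+E)$, a contradiction.

Hence $\Lambda=\infty$, which is (C1). By Step~3 we have $b=\infty$, and Steps~2 and~1 give (C2) and (C3). \qed

\section{Unwound words and cheapest expressions}\label{SecUnwound}

All paths in this section lie in $X(i)$. We fix the constants
$$\eta=\frac1{8r},\qquad\eps=\frac\eta{10}.$$

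\subsection{Unwound words are taut}

\begin{definition}\label{DefUnwound}
A reduced word is \emph{unwound in rank $i$} if there is no $j\le i$ for which it has a subword equal in $G(j-1)$ to $svt$, where $v$ is periodic of rank $j$, $|v|\ge(1-\eps)nj$, and $|s|,|t|\le\eps nj/4$.
\end{definition}

An unwound word may go the long way around relators of many different ranks, so we cannot expect it to be a uniform quasigeodesic. The following weaker property is enough. A path is \emph{$(K,s)$-taut} if each subpath, with ends at distance $d$ say, is a concatenation of at most $K$ subpaths of diameter $\le\max\{d/2,s\}$.

Let $K$ be a constant. At any scale $s'\gg s$, a $(K,s)$-taut path of diameter $\lesssim s'$ converges to an arc traversed monotonically, or to a point. Indeed, repeated subdivision gives parametrizations that are uniformly H\"older up to an additive error $\lesssim s$, and tautness forces every closed subpath of the limit to be constant.

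\begin{lemma}\label{LemTaut}
A word that is unwound in rank $i$ labels a $(10/\eps,1)$-taut path.
\end{lemma}

\begin{proof}
Let $p$ be a shortest subpath that has no subdivision of the required kind, and let $d$ be the distance between its ends. Its proper subpaths do have such subdivisions, so $p$ is taut with a larger constant. If $d\ll n$ then $p$ is a geodesic by (O4), which is impossible. So at scale $d$ the limit of $p$ is an arc.

If this arc covers at most the fraction $1-\eps/2$ of each circle, then by (T3) it has length $\le2/\eps$, and $p$ can be subdivided after all. Otherwise there are a subpath $p'$, a cell of some rank $j\le i$ with $nj\asymp d$, and an arc $v$ of that cell with $|v|\ge(1-\eps)nj$, such that $p'$ and $v$ have the same limit. Join $p'$ to $v$ by a ladder of geodesics in which every small loop has length $\ll nj$. By (O4) these loops are trivial in $G(j-1)$. This contradicts Definition~\ref{DefUnwound}.
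\end{proof}

Call a path \emph{regular} if it is $(K,L)$-taut for some constant $K$, and if at scale $L$ each subpath of diameter $\lesssim L$ converges monotonically to an arc or a point. Segments of lines are regular, and so are paths labelled by words unwound in rank $i$. Given an oriented segment $J$ of a line with $|J|\asymp L$, a path \emph{follows} $J$ if some subpath converges to $J_\omega$ at scale $L$. A regular path can follow $J$ or its reverse at most once.

\begin{lemma}\label{LemFollow}
Let $p,q$ be regular paths whose initial points, and whose terminal points, are at distance $\le\rho L+o(L)$ for a constant $\rho\ge0$. If $p$ follows $J$, then $q$ follows, in some direction, the segment obtained by removing length $\rho L$ from each end of $J$. If $\rho=0$, then $p$ and $q$ follow the same segments, in the same directions and the same order.
\end{lemma}

\begin{proof}
Suppose that the Hausdorff distance $s$ between $p$ and $q$ satisfies $s\gg L$, and is attained at $m\in p$, say. Follow $p$ from $m$ in each direction until it ends or reaches distance $(K+2)s$ from $m$. Connect these two points to nearest points of $q$. By tautness, Lemma~\ref{LemBridge} applies at scale $s$. There are no circles at this scale, so we have a contradiction. Hence $s\lesssim L$.

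Now work at scale $L$. Extend the subpath following $J$ in each direction, either to the end of $p$ or so far that a shortest connector to $q$ misses $J_\omega$. By Proposition~\ref{PropCactus}(1), all points of $J_\omega$ are cut points of the resulting arc. The connectors cover at most length $\rho$ at each end of $J_\omega$, so the rest lies on the limit of a subpath of $q$. The first assertion follows from (T4).

Let $\rho=0$. Suppose that $p$ passes a point $z$ of a followed segment before it follows $J$, while $q$ passes $z$ afterwards. Apply the first assertion to the initial subpaths ending near $z$. It shows that $p$ follows $J$ or its reverse twice, which is impossible. So the order is preserved. Subdividing a segment shows that directions are preserved too.
\end{proof}

\subsection{Cheapest expressions}

An \emph{expression} for an element of $G(i)$ is a way of writing it as a product of letters and \emph{blocks}, where a block is any periodic word of rank $i+1$. Each letter costs $1$. Each block costs $\eps L$, whatever its length. An expression labels a path starting at $1$, in which each block is a segment of a line.

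\begin{lemma}\label{LemCheap}
The path $P$ of a cheapest expression is regular, and its blocks lie on distinct lines. If a subpath of $P$ follows a segment of a line $c$ of length $\ge2\eps L$, then all but length $o(L)$ of that subpath lies in a block on $c$.
\end{lemma}

\begin{proof}
Each block has length $\ge\eps L$. Two blocks on one line could be replaced, together with everything between them, by a single block. So the lines are distinct.

Define the cost of a subpath by counting its letters and the blocks that it wholly contains. A subword of a block is a block, so minimality gives three bounds on this cost:
\begin{enumerate}
\item it is at most the distance between the ends;
\item it is at most $\eps L+2R$ if both ends are within $R$ of one line;
\item it is at most $R$ if one end abuts a block and the other is within $R$ of the line of that block.
\end{enumerate}

A subpath of length $\lesssim L$ converges at scale $L$ to a concatenation of finitely many geodesics. By (1), a nonconstant closed subpath of this limit would consist of parts of just two blocks, which contradicts Proposition~\ref{PropCactus}(1). A subpath on a circle contains no nondegenerate part of a block, so by (1) it covers at most half of the circle. The limit is therefore a geodesic. In particular, subpaths of diameter $\lesssim L$ have length $\lesssim L$.

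Consider a shortest subpath violating $(3,L)$-tautness, with ends at distance $d$. It is taut with a larger constant. If $d\lesssim L$, it converges to a geodesic at scale $L$. If $d\gg L$, it converges at scale $d$ to an arc in a space without circles, which is again a geodesic. In either case it can be cut into three suitable parts. Thus $P$ is regular.

In the last assertion, blocks on lines other than $c$ contribute length $o(L)$ to the subpath. By (2) there is a block on $c$. Let $z$ be a point of the subpath outside this block. By (3), the part of $P$ between $z$ and the block consists of $o(L)$ letters and part of at most one other block. That part has both ends within $o(L)$ of $c$, so it has length $o(L)$ by (O3).
\end{proof}

\section{Proof of the Main Theorem}\label{SecMain}

The idea is as follows. Suppose that a basis word follows a line for almost the length $L$ of a relator. As we fold the basis down to the standard rose, the edges carrying this passage get shorter. We stop when the longest of them has diameter about $\eta L$. Much of the passage is then carried by a subgraph of negligible volume, and Corollary~\ref{CorLoop} finds a shift of the line in that subgraph. Twisting the longest edge $n$ times backwards around this shift unwinds the passage. The twist affects other passages as well, but each of these already has length about $\eta L$ or more, so none becomes too long in the opposite direction.

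\subsection{Unwinding a basis}

The next statement is for a single exponent, and does not use the conventions on sequences.

\begin{proposition}\label{PropUnwind}
For each $r\ge2$ there exists $n_0$ such that the following holds for all odd $n\ge n_0$ and all finite $i$. For every basis $w_1,\dots,w_r$ of $F$ there is $\tau\in\D_n$ such that each $\tau(w_l)$ is unwound in rank $i$ and equals $w_l$ in $G(i)$.
\end{proposition}

\begin{proof}[Proof of the Main Theorem]
Lemma~\ref{LemTaut} holds along every sequence of exponents, so it holds for all large odd $n$ and all $i$. Let $a_1,\dots,a_r$ be the standard basis, and let $\phi\in\Aut(F)$ act trivially on $B(r,n)$. For some finite $i$ we have $\phi(a_l)=a_l$ in $G(i)$ for all $l$. By Proposition~\ref{PropUnwind} there is $\tau\in\D_n$ such that each $\tau\phi(a_l)$ is unwound in rank $i$ and equals $a_l$ in $G(i)$. By Lemma~\ref{LemTaut}, its path in $X(i)$ has diameter $\le10/\eps$. For large $n$, balls of this radius are trees by (O4). So $\tau\phi(a_l)=a_l$ in $F$, and $\phi\in\D_n$.

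If $\phi$ induces an inner automorphism of $B(r,n)$, we first compose it with an inner automorphism of $F$. This gives the statement about $\Out(F)$.
\end{proof}

\subsection{Proof of Proposition~\ref{PropUnwind}}

The proposition is trivial in rank $0$. Suppose that it fails for a sequence of exponents $n\to\infty$. For each $n$, let $i+1$ be the least rank in which it fails, and fix a basis for which it fails.

Consider all bases in its $\D_n$-orbit that have the same image in $G(i+1)$, together with all expressions $P_1,\dots,P_r$ for their images in $G(i)$. Minimize the total cost. Subject to that, minimize lexicographically the list of all block lengths, arranged in decreasing order. This complexity depends only on the expressions. Since the proposition holds in rank $i$, we may therefore take a minimizing basis $w_1,\dots,w_r$ that is unwound in rank $i$.

Some $w_l$ is not unwound in rank $i+1$. By Lemma~\ref{LemFollow} with $\rho=\eps/4$, it follows a segment of length $(1-3\eps/2)L$. By Lemmas~\ref{LemFollow} and~\ref{LemCheap}, the greatest block length $\ell$ satisfies
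$$\ell\ge(1-2\eps)L.$$
Take a block of length $\ell$, lying on a line $c$, and a segment $J$ of that block of length $(1-2\eps)L+o(L)$. The corresponding basis word has a subword $W$ that follows $J$. We shall lower the complexity.

\paragraph{Step 1: Folding.} Let $\Gamma_0$ be the subdivided rose whose petals spell $w_1,\dots,w_r$. Mark the base vertex and the two ends of $W$. By Stallings \cite{St}, there is a sequence of folds $\Gamma_0\to\Gamma_1\to\cdots$ ending at the standard rose. Each fold identifies two edges with the same letter and is a homotopy equivalence.

Call a vertex of $\Gamma_t$ \emph{natural} if it is marked or has valence $\ne2$. These vertices divide $\Gamma_t$ into \emph{natural edges}. The graph is covered by the reduced loops $w_l$, so folds occur only at natural vertices, and only the base vertex can have valence $1$. Hence there are at most $3r+1$ natural edges.

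Let $\mu(t)$ be the greatest diameter in $X(i)$ of the label of a natural edge crossed by $W$. A natural edge with its first and last letters removed survives the next fold inside a natural edge, so $\mu(t+1)\ge\mu(t)-2$. Initially $\mu>\eta L$, and finally $\mu=1$. We can therefore choose $\Gamma=\Gamma_t$ with $|\mu(t)-\eta L|\le2$. Let $e$ be a natural edge realizing $\mu(t)$.

\paragraph{Step 2: Finding a loop.} Let $e'$ be a natural edge crossed by $W$ whose diameter is $\asymp L$. Each passage of a basis word through $e'$ is a translate of a subpath of $W$ or its reverse, so it follows a segment of a unique line. We claim:
\begin{itemize}
\item[$(**)$] two passages of $w_l$ through $e'$ that follow the same line differ by at least $n-1$ shifts of that line.
\end{itemize}
The element taking one passage to the other stabilizes the line, so it is $u^k$ for a shift $u$ and some $k\ge0$. Suppose $k<n-1$. The subpath containing both passages has diameter $\lesssim L$, and by (T4) it converges monotonically to a segment of the line. So we may assume that the two passages through $e'$ are consecutive. They have the same direction, and $k\asymp n$. Now $u^k$ is represented by a loop crossing $e'$ once, which is primitive. As $1<k<n-1$, this contradicts Lemma~\ref{LemShift}.

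In particular, $W$ crosses each such $e'$ only once. These crossings account for at most $(3r+1)\eta L+o(L)<L/2$ of the length of $J$. So $W$ has a subpath $W'$, with ends at distance $\asymp L$, that crosses only natural edges of diameter $\ll L$. These edges form a connected subgraph $\Theta_0\subset\Gamma$. It is a labelled graph of volume $\ll L$, because the fundamental group of a subgraph is a free factor.

Base $\Theta_0$ at the beginning of $W'$, close up $W'$ by an embedded path in $\Theta_0$, and apply Corollary~\ref{CorLoop}. We get a loop in $\Theta_0$ that, read from the beginning of $W'$, represents in $G(i)$ the shift of $c$ in the direction of $W$. Transport this loop along $W$ to the nearer end of $e$. Since $W$ crosses $e$ only once, the resulting loop $\lambda$ does not cross $e$.

\paragraph{Step 3: Twisting.} Let $\tau\in\Aut(F)$ be induced by the homotopy equivalence of $\Gamma$ that inserts $\lambda^{-n}$ at that end of $e$, with $e$ oriented by $W$, and fixes the other natural edges.

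We check that $\tau\in\D_n$. If $e$ does not separate $\Gamma$, then $\tau$ is the $n$th power of a twist. If $e$ separates, then $F=H_1*H_2$, and $\tau$ conjugates one factor by $w^n$ for some $w\in H_1\cup H_2$. After composing with conjugation by $w^{\pm n}$ if necessary, $w$ lies in the factor that is fixed. Such an automorphism is a product of $n$th powers of twists, two for each generator of the other factor.

Since $\lambda^n$ is trivial in $G(i+1)$, we have $\tau(w_l)=w_l$ in $G(i+1)$. To compute in $G(i)$, let $u_1,\dots,u_m$ be the shifts of the lines followed by the successive passages of $w_l$ through $e$, each taken in the direction of travel. Then
$$\tau(w_l)=u_1^{-n}\cdots u_m^{-n}\,w_l\quad\text{in }G(i).$$
By Lemmas~\ref{LemFollow} and~\ref{LemCheap}, each passage lies along a block of $P_l$ up to an error $o(L)$, and directions and order agree. So we obtain an expression for $\tau(w_l)$ as follows. A block of length $\ell'$ that carries $M\ge1$ passages is replaced by the periodic word that starts at the same phase and has signed length $\ell'-ML$. The cost does not increase.

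We claim that every altered block now has length $<\ell$. This is clear if $\ell'\ge ML$. In general $(**)$ gives
$$\ell'\ge(M-1)(L-L/n)+\eta L-o(L),$$
and therefore
$$ML-\ell'\le(1-\eta)L+(M-1)L/n+o(L).$$
For $M=1$ the right side is less than $(1-2\eps)L\le\ell$. For $M\ge2$ it is less than $\ell'\le\ell$. This proves the claim.

The block containing $J$ had length $\ell$ and has been altered. So either the cost or the list of block lengths has decreased. This contradicts minimality, and proves Proposition~\ref{PropUnwind}. \qed

\end{document}
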